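\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ri}{\mathfrak{o}}
\newcommand{\mi}{\mathfrak{p}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\p}{\varpi}
\newcommand{\C}{\mathbf{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\Sph}{\mathcal{S}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}

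\title[Newforms for unitary and symplectic groups]{On newforms and epsilon factors attached to arbitrary irreducible representations of unitary and symplectic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a unitary or symplectic group over a $p$-adic field. Each even lattice $\LL$ in the underlying space defines an open compact subgroup $K(\LL)$ of $G$. For every irreducible representation $\pi$ of $G$, we prove that the lattices which are maximal subject to $\pi^{K(\LL)}\neq 0$ all have the same level. This level is the exponent of the $\varepsilon$-factor of $\pi$ plus an explicit defect, given by two first occurrence indices in the theta correspondence. On the corresponding newforms, the doubling zeta integral of a spherical section is a scalar, equal to the $L$-factor of $\pi$ times an explicit polynomial. We do not assume that $\pi$ is generic or tempered, that $G$ is quasi-split or unramified, or that $p$ is odd.
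\end{abstract}

\maketitle

\section*{Introduction}
The level of an elliptic newform is visible in the functional equation of its $L$-function, and its Hecke eigenvalues give the Euler factors at all primes. Both facts are local. Let $F$ be a finite extension of $\mathbf{Q}_p$, with ring of integers $\ri_F$ and maximal ideal $\mi_F$.

\begin{thm}[\cite{Casselman}, \cite{Deligne}]\label{thm:gl2}
Let $\pi$ be an infinite-dimensional irreducible representation of $\mathrm{GL}_2(F)$. Consider the vectors fixed by all matrices in $\mathrm{GL}_2(\ri_F)$ whose last row is congruent to $(0,1)$ modulo $\mi_F^m$.

(i) The least $m$ for which a non-zero such vector exists is the exponent of the $\varepsilon$-factor of $\pi$.

(ii) For this $m$ the fixed vectors form a line, and the zeta integral of a suitable generator is $L(s,\pi)$.
\end{thm}

Jacquet, Piatetski-Shapiro and Shalika \cite{JPSS} extended this to generic representations of $\mathrm{GL}_n$. Atobe, Kondo and Yasuda \cite{AKY} found newforms for all irreducible representations of $\mathrm{GL}_n$ by enlarging the family of compact subgroups. For odd orthogonal groups, see \cite{RS}, \cite{Gross} and \cite{Cheng2}.

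For unramified $\U(2,1)$, Miyauchi \cite{M1} conjectured that the zeta integral of a newform is the $L$-factor. He showed that this implies the analogue of (i), and proved it for generic supercuspidal representations. He treated the remaining generic representations in \cite{M2}. Atobe, Oi and Yasuda \cite{AOY} and Cheng \cite{Cheng1} established newforms for generic representations of unramified $\U(2r+1)$. Atobe \cite{Atobe} treated tempered generic representations of unramified quasi-split $\U(2r)$, under a condition on the central character. These theories leave out many representations. For instance, a non-generic tempered representation of $\U(2r+1)$ has no fixed vector under any of the subgroups used in \cite{AOY}.

In this paper we determine the relation between levels, $\varepsilon$-factors and $L$-factors for all irreducible representations of all unitary and symplectic groups over $F$. Let $E$ be $F$ or a quadratic extension of $F$, let $V$ be a skew-hermitian space over $E$, and put $G=\U(V)$. To an even lattice $\LL$ in $V$, with dual $\LL^\sharp$, we attach the group
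\[
K(\LL)=\{g\in G\mid (g-1)\LL^\sharp\subset\LL\}.
\]
The \emph{level} of $\LL$ is the length of $\LL^\sharp/\LL$, with a constant shift when $E/F$ is ramified and $\dim V$ is odd. Let $N$ be the degree of the standard $L$-function of $G$, and let $c(\pi)$ be the conductor exponent of the standard $\varepsilon$-factor of $\pi$. There are two Witt towers of unramified type which pair with $V$ in the theta correspondence. We write $m^\pm(\pi)$ for the dimensions at which $\pi$ first occurs in them, and put
\[
\delta(\pi)=\max(0,\,m^+(\pi)-N-1)+\max(0,\,m^-(\pi)-N-1).
\]

\begin{thm}[Theorem~\ref{thm:main}]\label{thm:intro}
Let $\pi$ be an irreducible smooth representation of $G$, and let $\LL$ be maximal among the even lattices such that $\pi^{K(\LL)}\neq0$.

(i) The level of $\LL$ is $c(\pi)+\delta(\pi)$.

(ii) The doubling zeta integral of the normalized spherical section attached to $\LL$ acts on $\pi^{K(\LL)}$ by the scalar $L(s+\frac12,\pi)Q_\pi$. Here $Q_\pi$ is an explicit polynomial in $q_E^{-s}$ of degree $\delta(\pi)$.
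\end{thm}

So no representation has a fixed vector below its conductor, and it has one at its conductor exactly when $\delta(\pi)=0$. In that case a single zeta integral of any newform gives the $L$-factor. The defect can be large, and it accounts for the parity phenomenon for $\U(2r)$ in \cite{Atobe}. For tempered $\pi$ it can be read off from the enhanced $L$-parameter by \cite{AG}.

The main step of the proof concerns the module spanned by all translates of the spherical section in the Siegel degenerate principal series of the doubled group. These translates are indexed by self-dual lattices. We show that the $K(\LL)$-invariants of this module are spanned by the sections whose lattice contains $\LL$ (Theorem~\ref{thm:key}). For maximal $\LL$, this says that the zeta integral is a scalar function times an invertible matrix of Laurent polynomials. The functional equation forces that matrix to be constant. The conservation relation then locates the zeros of the scalar.

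Theorem~\ref{thm:key} is modelled on Waldspurger's description of the invariants in the lattice model of the Weil representation for odd $p$ (\cite{MVW} Chapter 5). The groups $K(\LL)$ already occur there for sublattices of a self-dual lattice, and Atobe \cite{Atobe} used Waldspurger's result to transfer newforms through the theta correspondence. Our argument is a different one, and it holds over $\C[q_E^{\pm s}]$ for every $p$. Gross \cite{Gross} described the level subgroups of odd orthogonal groups by lattices, and the groups of \cite{AKY} are the analogues of $K(\LL)$ for $E=F\times F$. Doubling integrals of almost unramified representations were computed in \cite{Liu} and \cite{Chi}.

The paper is arranged as follows. Section~\ref{sec:pre} contains the definition of newforms and some lemmas on lattices. Section~\ref{sec:dbl} states the results on the doubling method and the theta correspondence which we use. In section~\ref{sec:main}, we state the main theorem and draw some consequences. In section~\ref{sec:zeta}, we show that the zeta integral is a scalar on newforms. In section~\ref{sec:pf}, we compute this scalar and the level.

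One part of Theorem~\ref{thm:gl2} does not survive in this generality: a space of newforms need not be a line (Example~\ref{ex:sl2}). We do not determine its dimension, nor which lattices of level $c(\pi)+\delta(\pi)$ carry newforms.

\section{Preliminaries}\label{sec:pre}
We fix notation in subsection~\ref{ss:not} and define newforms in subsection~\ref{ss:new}. In subsection~\ref{ss:lat}, we relate even lattices in $V$ to self-dual lattices in the doubled space.

\subsection{Notations}\label{ss:not}
Let $E$ be $F$ or a quadratic field extension of $F$, and let $a\mapsto\bar a$ generate $\mathrm{Gal}(E/F)$. The words \emph{unramified} and \emph{ramified}, applied to $E/F$, will imply $E\neq F$. We write $\ri$, $\mi$ and $\p$ for the ring of integers, the maximal ideal and a uniformizer of $E$, and we take $\p\in F$ unless $E/F$ is ramified. The residue fields of $F$ and $E$ have $q$ and $q_E$ elements. The different of $E/F$ is $\mi^d$. We fix an additive character $\psi$ of $F$ with conductor $\ri_F$.

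Put $\dd_j=\{t-\bar t\mid t\in\mi^j\}$ and $\dd=\dd_0$. If $E\neq F$, then $\dd$ is spanned over $\ri_F$ by a generator of $\mi^d$, which is $\p-\bar\p$ in the ramified case. We have $\dd_2=\p\bar\p\,\dd$ and $\dd_1=\dd\cap\mi$. The latter is $\mi_F\dd$ in the unramified case and $\dd$ in the ramified case.

Let $V$ be an $E$-space of dimension $n\geq1$ with a non-degenerate form $\ip{\,,\,}$, linear in the first variable, such that $\ip{y,x}=-\overline{\ip{x,y}}$. Its isometry group $G$ is symplectic if $E=F$ and unitary otherwise. We put
\[
N=n+1\quad(E=F),\qquad N=n\quad(E\neq F).
\]
Lattices are $\ri$-lattices of full rank. For lattices $A$ and $B$ in the same space, we put
\[
[A:B]=\operatorname{length}A/(A\cap B)-\operatorname{length}B/(A\cap B).
\]
Representations are smooth and complex.

\subsection{Newforms}\label{ss:new}
For a lattice $\LL$ in a skew-hermitian space, put $\LL^\sharp=\{x\mid\ip{x,\LL}\subset\ri\}$. We call $\LL$ \emph{even} if $\LL\subset\LL^\sharp$ and $\ip{x,x}\in\dd$ for all $x\in\LL$. If $E\neq F$, the second condition implies the first by polarization. For an even lattice $\LL$ in $V$, we define the open compact subgroup
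\[
K(\LL)=\{g\in G\mid(g-1)\LL^\sharp\subset\LL\}
\]
and the \emph{level}
\[
\ell(\LL)=\begin{cases}[\LL^\sharp:\LL],& n\text{ even},\\ [\LL^\sharp:\LL]-d,& n\text{ odd}.\end{cases}
\]
If $\LL\subset\LL'$, then $K(\LL)\subset K(\LL')$. The groups $K(\p^j\LL)$ form a basis of neighbourhoods of $1$, and an even lattice lies in only finitely many even lattices. Hence the lattices in the following definition exist.

\begin{defn}
Let $\pi$ be an irreducible representation of $G$. A \emph{newform lattice} for $\pi$ is a maximal element, for inclusion, of the set of even lattices $\LL$ with $\pi^{K(\LL)}\neq0$. For such $\LL$, the non-zero vectors in $\pi^{K(\LL)}$ are called \emph{newforms}. We write $\ell(\pi)$ for the least level of an even lattice $\LL$ with $\pi^{K(\LL)}\neq0$.
\end{defn}

\begin{ex}
Let $G$ be unramified $\U(2,1)$, realized as in \cite{M1}, and multiply its hermitian form by $\p^{-m}$ and by a unit of trace zero. The lattice $\LL_m=\ri\oplus\mi^m\oplus\mi^m$ is even of level $m$, and $K(\LL_m)$ is Miyauchi's group $K_m$. The larger even lattices give conjugates of the groups $K_{m-2j}$. So the newforms of \cite{M1} are newforms in our sense.
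\end{ex}

For $g\in G$, let $j_\LL(g)$ be the length of $((g-1)\LL^\sharp+\LL)/\LL$. The sets on which $j_\LL$ takes a given value are open, compact and bi-$K(\LL)$-invariant, and $j_\LL$ vanishes exactly on $K(\LL)$. The generating series of the corresponding Hecke operators is
\begin{equation}\label{eq:ZL}
Z_\LL(X)=\frac1{\vol K(\LL)}\int_GX^{j_\LL(g)}\pi(g)\,dg\ \in\ \End(\pi^{K(\LL)})[[X]].
\end{equation}
Its constant term is the identity.

\subsection{Lattices in the doubled space}\label{ss:lat}
Let $V^-$ be $V$ with the form negated. Put $V^\square=V\oplus V^-$ and $H=\U(V^\square)\supset G\times G$. We identify $V$ with the first summand. Let $\BB$ be the set of even lattices $\Lambda$ in $V^\square$ with $\Lambda=\Lambda^\sharp$. An even lattice $\LL$ in $V$ gives the element
\[
\Lambda_\LL=\{(x,y)\in\LL^\sharp\oplus\LL^\sharp\mid x-y\in\LL\}
\]
of $\BB$, and $\Lambda_\LL\cap V=\LL$.

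For $\Lambda\in\BB$, the space $\wt\Lambda=\Lambda/\p\Lambda$ is non-degenerate of dimension $2n$. It is skew-hermitian if $E/F$ is unramified, and symplectic otherwise. A \emph{Lagrangian} of $V^\square$ or of $\wt\Lambda$ is a totally isotropic subspace of dimension $n$.

\begin{lem}\label{lem:hensel}
Let $x,y$ lie in an even lattice, with $\ip{x,y}=1$ and $\ip{x,x}\in\dd_j$, where $j=1$ or $2$. Then $x+ty$ is isotropic for some $t\in\mi^j$.
\end{lem}
\begin{proof}
We may assume $E\neq F$. Choose $t_1\in\mi^j$ such that $t_1-\bar t_1$ generates $\dd_j$. For $t=at_1$ with $a\in\ri_F$, the condition reads
\[
\ip{x,x}-a(t_1-\bar t_1)+a^2t_1\bar t_1\ip{y,y}=0.
\]
Since $t_1\bar t_1\dd\subset\mi_F\dd_j$, Hensel's lemma gives a solution.
\end{proof}

\begin{lem}\label{lem:basis}
Let $\Lambda\in\BB$ and let $A\subset\wt\Lambda$ be totally isotropic of dimension $t$. Then $\Lambda$ has a basis $e_1,\dots,e_n,e'_1,\dots,e'_n$ with $\ip{e_i,e_j}=\ip{e'_i,e'_j}=0$ and $\ip{e_i,e'_j}=\delta_{ij}$, such that the images of $e_1,\dots,e_t$ span $A$. In particular, $H$ acts transitively on $\BB$.
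\end{lem}
\begin{proof}
Extend a basis of $A$ to a basis of a Lagrangian of $\wt\Lambda$, and lift it to $x_1,\dots,x_n\in\Lambda$. Choose $y\in\Lambda$ with $\ip{x_i,y}=\delta_{i1}$. By Lemma~\ref{lem:hensel}, there is an isotropic vector $e_1\in x_1+\mi y$. Scale $y$ by a unit so that $\ip{e_1,y}=1$. As $\ip{y,y}\in\dd$, there is an isotropic vector $e'_1\in y+\ri e_1$. The orthogonal complement of $e_1,e'_1$ in $\Lambda$ is even and self-dual, and its reduction contains the images of $x_2,\dots,x_n$. We conclude by induction.
\end{proof}

\begin{lem}\label{lem:glue}
Let $\Lambda\in\BB$ and $\LL=\Lambda\cap V$. Then $\Lambda=(1,g)\Lambda_\LL$ for some $g\in G$. In particular, $K(\LL)\times1$ stabilizes $\Lambda$.
\end{lem}
\begin{proof}
Put $\LL'=\Lambda\cap V^-$. The images $A$ and $A'$ of $\LL$ and $\LL'$ in $\wt\Lambda$ have dimension $n$, and $A'=A^\perp$. Write $A=A_0\oplus B$ and $A'=A_0\oplus B'$, where $A_0=A\cap A'$. The spaces $B$ and $B'$ are non-degenerate, mutually orthogonal and of the same dimension. Hence there is an anti-isometry $B\to B'$. Take the sum of its graph and a totally isotropic complement of $A_0$ in $(B\oplus B')^\perp$. This is a Lagrangian which meets $A$ and $A'$ trivially.

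By Lemma~\ref{lem:basis}, it is the reduction of $Y\cap\Lambda$ for a Lagrangian $Y$ of $V^\square$. Then
\[
\Lambda=(Y\cap\Lambda)\oplus\LL=(Y\cap\Lambda)\oplus\LL',
\]
so $Y=\{(x,gx)\mid x\in V\}$ for some $g\in G$. Since $\Lambda$ is self-dual, its projections to $V$ and $V^-$ are $\LL^\sharp$ and $\LL'^\sharp$. Therefore $Y\cap\Lambda=\{(x,gx)\mid x\in\LL^\sharp\}$ and $\LL'=g\LL$. This gives $\Lambda=(1,g)\Lambda_\LL$.
\end{proof}

\section{The doubling method}\label{sec:dbl}
This section collects the results which we quote. We treat zeta integrals, local factors and the theta correspondence in turn. Throughout, $\pi$ is an irreducible representation of $G$, and
\[
X=q_E^{-s-N/2},\qquad X^*=q_E^{-N}X^{-1},\qquad R=\C[X,X^{-1}].
\]
Thus $X\mapsto X^*$ corresponds to $s\mapsto-s$. The half plane $\mathrm{Re}(s)\geq0$ corresponds to the punctured disc
\[
\Omega=\{\alpha\in\C\mid0<|\alpha|\leq q_E^{-N/2}\}.
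\]

\subsection{Zeta integrals}
Consider pairs $(Y,D)$, where $Y$ is a Lagrangian of $V^\square$ and $D$ is a lattice in $Y$. Let $\II$ be the $R$-module of $R$-valued functions $f$ on such pairs which are fixed by an open subgroup of $H$ and satisfy
\[
f(Y,D')=X^{[D':D]}f(Y,D).
\]
The action is $(hf)(Y,D)=f(h^{-1}Y,h^{-1}D)$.

Fix a lattice $D_0$ in $V$. For $g\in G$, put $Y_g=\{(x,gx)\mid x\in V\}$ and $D(g)=\{(x,gx)\mid x\in D_0\}$. Let $P$ be the stabilizer of $Y_1$. The map sending $f$ to the function $h\mapsto(hf)(Y_1,D(1))$ identifies $\II$ with the module of holomorphic sections, polynomial in $q_E^{\pm s}$, of the normalized induced representation $I(s)=\mathrm{Ind}_P^H|\det|_E^s$.

Let $\EE=\pi\otimes\pi^\vee$, viewed as a space of finite rank endomorphisms of $\pi$. The zeta integral of Piatetski-Shapiro and Rallis \cite{PSR} is
\[
Z(f)=\int_Gf(Y_g,D(g))\,\pi(g)\,dg,\qquad f\in\II.
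\]
It converges for $\mathrm{Re}(s)$ large and satisfies
\begin{equation}\label{eq:equiv}
Z((g_1,g_2)f)=\pi(g_2)Z(f)\pi(g_1)^{-1}.
\end{equation}

For $\Lambda\in\BB$, we define the \emph{spherical section} $f_\Lambda\in\II$ by
\[
f_\Lambda(Y,D)=X^{[D:Y\cap\Lambda]}.
\]
We have $hf_\Lambda=f_{h\Lambda}$. Let $\Sph$ be the $R$-span of all the $f_\Lambda$. A vector $(x,gx)$ lies in $\Lambda_\LL$ if and only if $x\in\LL^\sharp$ and $(g-1)x\in\LL$. Hence
\begin{equation}\label{eq:ZfL}
Z(f_{\Lambda_\LL})=\vol K(\LL)\cdot X^{[D_0:\LL^\sharp]}Z_\LL(X).
\end{equation}

\subsection{$L$- and $\varepsilon$-factors}
Let $L(s,\pi)$, $\varepsilon(s,\pi,\psi)$ and $\gamma(s,\pi,\psi)$ be the standard local factors of Lapid and Rallis \cite{LR}. One has $L(s,\pi^\vee)=L(s,\pi)$. The \emph{conductor} $c(\pi)$ is the integer such that $\varepsilon(s,\pi,\psi)$ is a constant multiple of $q_E^{-(c(\pi)+Nd)s}$.

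\begin{thm}[\cite{LR}, \cite{Yamana} sections 3 and 5, in particular Theorem 5.2]\label{thm:Y}
(i) For $f\in\II$, the quotient $Z(f)/L(s+\frac12,\pi)$ lies in $\EE\otimes R$.

(ii) For each $\alpha\in\Omega$, this quotient is non-zero at $X=\alpha$ for some $f\in\II$.

(iii) Let $M^\dagger(s):I(s)\to I(-s)$ be the normalized intertwining operator. There is a constant $C\neq0$ such that
\[
\frac{Z(M^\dagger(s)f)}{L(\frac12-s,\pi)}=C\,\varepsilon(s+\tfrac12,\pi,\psi)\frac{Z(f)}{L(s+\frac12,\pi)},\qquad f\in\II.
\]
\end{thm}

Yamana states (i) and (ii) for good sections. Holomorphic sections are good, and good sections are holomorphic for $\mathrm{Re}(s)\geq0$, which gives the form above.

Define $b(X)$ by
\begin{equation}\label{eq:b}
b(X)^{-1}=\begin{cases}
(1-X)\prod_{i=1}^{n/2}(1-q^{2i}X^2),&E=F,\\[2pt]
\prod_{i=0}^{n-1}(1-(-q)^iX),&E/F\text{ unramified},\\[2pt]
\prod_{0\leq2i<n}(1-q^{2i}X^2),&E/F\text{ ramified}.
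\end{cases}
\end{equation}
It has neither zeros nor poles in $\Omega$. Up to a monomial, $M^\dagger(s)$ is the standard intertwining integral multiplied by the product of Tate factors
\[
\gamma_F(s-\tfrac{n-1}2,1,\psi)\prod_{j=1}^{n/2}\gamma_F(2s-2j+2,1,\psi)
\quad\text{or}\quad
\prod_{j=1}^n\gamma_F(2s-j+1,\omega_{E/F}^{n-j},\psi),
\]
according as $E=F$ or not. Here $\omega_{E/F}$ is the quadratic character attached to $E/F$. This product is a monomial times $b(X^*)/a(X)$, where $a(X)$ is the product of the $L$-factors in its denominators. By the Gindikin--Karpelevich formula, the standard integral multiplies a spherical section by a monomial times $a(X)/b(X)$.

Hence $M^\dagger(s)$ carries $bf_\Lambda$ to a monomial multiple of the same section at $-s$. The monomial does not depend on $\Lambda$, because $H$ is transitive on $\BB$. So Theorem~\ref{thm:Y} (iii) gives
\begin{equation}\label{eq:fe}
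P_\Lambda(X^*)=C_\pi X^{c(\pi)+\kappa_1}P_\Lambda(X),\qquad\text{where }P_\Lambda(X)=\frac{b(X)Z(f_\Lambda)}{L(s+\frac12,\pi)}.
\end{equation}
Here $C_\pi\neq0$, and the integer $\kappa_1$ depends neither on $\pi$ nor on $\Lambda$.

We shall determine the contribution of $\kappa_1$ from one example, using the following facts (\cite{LR} Theorem 4; for the last one see also \cite{GI} Theorem 11.5). For tempered $\pi$, the factor $L(s,\pi)$ has no pole in $\mathrm{Re}(s)>0$. The $\gamma$-factor is multiplicative under parabolic induction. For the trivial representation $\mathbf 1$, up to a constant,
\begin{equation}\label{eq:triv}
\gamma(s,\mathbf 1,\psi)=\prod_{j=1}^N\gamma_E(s+\tfrac{N+1}2-j,1,\psi\circ\Tr_{E/F}).
\end{equation}

\subsection{The theta correspondence}
Let $W$ be a hermitian space over $E$; if $E=F$, this means a quadratic space of even dimension. We give $V\otimes_EW$ the symplectic form obtained by applying $\Tr_{E/F}$ to the product of the two forms. Together with $\psi$ and a splitting character $\chi$ of $E^\times$, this defines a Weil representation $\omega_{V,W}$ of $G$. (For $E=F$, the character $\chi$ is the discriminant character of $W$.) We write $\theta_W(\pi)\neq0$ if $\pi$ is a quotient of $\omega_{V,W}$.

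We use two Witt towers. The tower $\WW^+$ consists of the split spaces of even dimension, with $\chi=1$. For the tower $\WW^-$, the character $\chi$ is the unramified quadratic character of $E^\times$, and the anisotropic kernel is
\begin{itemize}
\item the unramified quadratic extension of $F$ with the polar form of its norm, if $E=F$;
\item $E$ with the form $x\bar y$, if $E/F$ is unramified;
\item zero, if $E/F$ is ramified.
\end{itemize}
Each of these has a companion tower, namely the other Witt tower with the same $\chi$. Every space in these four towers is isometric to its negative.

Let $m^\pm(\pi)$ be the least dimension of a space $W\in\WW^\pm$ with $\theta_W(\pi)\neq0$. Define $m_c^\pm(\pi)$ in the same way for the companion tower. Non-vanishing persists upwards in a tower, and the conservation relation \cite{SZ} says that
\begin{equation}\label{eq:cons}
m^\pm(\pi)+m_c^\pm(\pi)=2N+2.
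\end{equation}

For $\alpha\in\C^\times$, put $I_\alpha=\II/(X-\alpha)\II$, and let $S_\alpha$ be the image of $\Sph$ in $I_\alpha$. For $W$ in one of the four towers, put $\alpha_W=\chi(\p)q_E^{-\dim W/2}$. The Siegel--Weil sections form a submodule $\mathcal R(W)$ of $I_{\alpha_W}$, which is a quotient of $\omega_{V^\square,W}$.

\begin{prop}\label{prop:KS}
Let $\alpha\in\Omega$.

(i) If $\alpha\neq\alpha_W$ for all $W\in\WW^\pm$, then $S_\alpha=I_\alpha$.

(ii) If $\alpha=\alpha_W$ with $W\in\WW^\pm$, then $S_\alpha=\mathcal R(W)$ and $I_\alpha/S_\alpha\simeq\mathcal R(W')$. Here $W'$ is the space of dimension $2N-\dim W$ in the companion tower, and $\mathcal R(W')=0$ if there is no such space.
\end{prop}
\begin{proof}
We use the structure of $I_\alpha$ found in \cite{KR} and \cite{KS}; see also \cite{GQT} Proposition 5.2. In case (i), $I_\alpha$ is irreducible. In case (ii), one has $I_\alpha/\mathcal R(W)\simeq\mathcal R(W')$. Moreover, either $\mathcal R(W)$ is irreducible, or it has a unique maximal proper submodule, with quotient $\mathcal R(W'')$, where $W''\in\WW^\pm$ has dimension $2N-\dim W$.

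Each space in $\WW^\pm$ has a lattice $\mathcal M$ which is even and self-dual for the trace form. The characteristic function of $\mathcal M^n$ gives a non-zero spherical Siegel--Weil section. Thus $\mathcal R(W)$ and $\mathcal R(W'')$ both contain a vector fixed by the stabilizer of $\Lambda\in\BB$. Such vectors form a line in $I_\alpha$. Hence $f_\Lambda$ lies in $\mathcal R(W)$ and generates it.
\end{proof}

\section{The main theorem on local newforms}\label{sec:main}
For an irreducible representation $\pi$ of $G$, put
\[
\delta^\pm(\pi)=\max(0,m^\pm(\pi)-N-1)=\max(0,N+1-m_c^\pm(\pi)).
\]
We call $\delta(\pi)=\delta^+(\pi)+\delta^-(\pi)$ the \emph{defect} of $\pi$. It is the degree of the polynomial
\[
Q_\pi(X)=\prod_{\pm}\ \prod_{\substack{2N-m^\pm(\pi)<m<m^\pm(\pi)\\ m\equiv m^\pm(\pi)\ (\mathrm{mod}\ 2)}}(1\mp q_E^{m/2}X).
\]
The proof of the following theorem occupies sections~\ref{sec:zeta} and \ref{sec:pf}.

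\begin{thm}\label{thm:main}
Let $G$ be a unitary or symplectic group over a finite extension of $\mathbf Q_p$, and let $\pi$ be an irreducible representation of $G$.

(i) Every newform lattice for $\pi$ has level $c(\pi)+\delta(\pi)$. In particular,
\[
\ell(\pi)=c(\pi)+\delta(\pi).
\]

(ii) If $\LL$ is a newform lattice for $\pi$, then, with $X=q_E^{-s-N/2}$,
\[
b(X)Z_\LL(X)\,v=L(s+\tfrac12,\pi)\,Q_\pi(X)\,v,\qquad v\in\pi^{K(\LL)}.
\]

(iii) For any even lattice $\LL$ with $\pi^{K(\LL)}\neq0$, we have
\[
b(X)Z_\LL(X)=L(s+\tfrac12,\pi)\,Q_\pi(X)B_\LL(X),
\]
where $B_\LL\in\End(\pi^{K(\LL)})[X]$ has constant term $1$ and degree $\ell(\LL)-\ell(\pi)$. Moreover, $B_\LL(X^*)$ is a scalar monomial multiple of $B_\LL(X)$.
\end{thm}

Part (iii) is an operator-valued analogue of the functional equation of the Siegel series \cite{Ikeda}. Part (i) can also be used to compute a first occurrence index from fixed vectors alone.

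\begin{cor}\label{cor:scale}
Suppose that $E=F$ or that $E/F$ is unramified. Let $\ell'(\pi)$ be the least level of $\pi$ for the form $\p\ip{\,,\,}$. Then
\[
m^-(\pi)=N+1+\ell(\pi)-\ell'(\pi),\qquad\min(\ell(\pi),\ell'(\pi))=c(\pi)+\delta^+(\pi).
\]
\end{cor}
\begin{proof}
Rescaling the form does not change $G$ or $c(\pi)$. In the Weil representation it has the same effect as rescaling $W$ by $\p$. This preserves $\WW^+$ and exchanges $\WW^-$ with its companion. By (\ref{eq:cons}), the term $\max(0,m^-(\pi)-N-1)$ in the defect is replaced by $\max(0,N+1-m^-(\pi))$. Both formulas follow from Theorem~\ref{thm:main} (i).
\end{proof}

\begin{cor}\label{cor:gen}
Let $G$ be quasi-split and $\pi$ generic. After rescaling the form if necessary, the following hold.

(i) If $G$ is symplectic, or unitary with $n$ odd, then $\ell(\pi)=c(\pi)$, and $b(X)Z_\LL(X)$ acts on every newform by $L(s+\frac12,\pi)$.

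(ii) If $n$ is even and $E/F$ is unramified, then $\ell(\pi)$ is the even one of $c(\pi)$ and $c(\pi)+1$.

(iii) If $n$ is even and $E/F$ is ramified, then $c(\pi)\leq\ell(\pi)\leq c(\pi)+2$.
\end{cor}
\begin{proof}
We first recall why $\theta_W(\pi)\neq0$ forces the Witt index of $W$ to be at least $t=\lfloor(n-1)/2\rfloor$. Put $r=\lfloor n/2\rfloor$, and realize $\omega_{V,W}$ in the mixed model, on vector-valued functions of $(w_1,\dots,w_r)\in W^r$. A Whittaker functional is supported where $w_1,\dots,w_t$ span a totally isotropic subspace, by its equivariance under the unipotent elements which act through the Gram matrix. Suppose that $w_j$ lies in the span of $w_1,\dots,w_{j-1}$ for some $j\leq t$. Then a unipotent conjugate of the $j$-th simple root subgroup fixes this point and acts trivially on the fibre, while the generic character is non-trivial on it. So such points do not contribute, and the claim follows.

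The companion of a split tower has anisotropic kernel of dimension $4$ if $E=F$, and $2$ otherwise. Hence $m_c^+(\pi)\geq N+1$ for $N$ odd, and $m_c^+(\pi)\geq N$ for $N$ even. So $\delta^+(\pi)=0$ in the first case and $\delta^+(\pi)\leq1$ in the second. If $E/F$ is ramified, the same bounds hold for $\delta^-(\pi)$. Otherwise we can arrange $\delta^-(\pi)=0$ by Corollary~\ref{cor:scale}. Finally, all levels are even in case (ii).
\end{proof}

\begin{ex}\label{ex:sl2}
Let $G=\mathrm{SL}_2(F)$ with $p$ odd and the standard form. Let $\pi$ be compactly induced from a cuspidal representation $\sigma$ of $\mathrm{SL}_2(\ri_F/\mi_F)$ of dimension $q-1$. If $\LL$ has level $2a$, then $K(\LL)$ is the principal congruence subgroup of level $\mi^a$ in $\mathrm{SL}(\LL)$. The group $\mathrm{SL}(\LL)$ is conjugate to $\mathrm{SL}_2(\ri_F)$ exactly when $a$ is even. Thus $\ell(\pi)=4$ and $\ell'(\pi)=2$, and the corollaries give $c(\pi)=2$, $m^-(\pi)=6$ and $\delta(\pi)=2$. For the rescaled form, the space of newforms is $\sigma$, of dimension $q-1$.
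\end{ex}

Rescaling cannot always remove the defect. If $G$ is unitary and $\pi$ is a theta lift from the anisotropic hermitian plane, then $\delta^+(\pi)=n-1$.

\section{Zeta integrals of newforms}\label{sec:zeta}
In subsection~\ref{ss:nb}, we find linear relations among the spherical sections of neighbouring lattices. In subsection~\ref{ss:key}, we use them to compute the $K(\LL)$-invariants of $\Sph$. In subsection~\ref{ss:scalar}, we deduce that $Z_\LL(X)$ is a scalar on newforms.

\subsection{Neighbouring lattices}\label{ss:nb}
Let $M$ be an even lattice in $V^\square$, and let $\BB_M$ be the set of elements of $\BB$ containing $M$. For a Lagrangian $Y$, the lattice
\[
M_Y=M+(Y\cap M^\sharp)
\]
is even, and its dual is $M^\sharp\cap(Y+M)=M_Y$. So $M_Y\in\BB_M$. For $\Lambda,\Lambda'\in\BB$, put $\partial(\Lambda,\Lambda')=[\Lambda':\Lambda\cap\Lambda']$. If $\Lambda\in\BB_M$, then $Y\cap M_Y=Y\cap M^\sharp$ maps onto $M_Y/(M_Y\cap\Lambda)$ with kernel $Y\cap\Lambda$. Therefore
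\begin{equation}\label{eq:dist}
f_\Lambda(Y,D)=X^{\partial(\Lambda,M_Y)}f_{M_Y}(Y,D),\qquad\Lambda\in\BB_M.
\end{equation}

Take a basis as in Lemma~\ref{lem:basis}, and let $M$ be spanned by this basis with $e'_1,\dots,e'_t$ replaced by $\p e'_1,\dots,\p e'_t$. Then $M^\sharp/M$ is a space of dimension $2t$ over $\ri/\mi$. If $E=F$ or $E/F$ is unramified, the form $\p\ip{\,,\,}$ makes it a symplectic or skew-hermitian space. If $E/F$ is ramified, it carries the quadratic form
\[
x\longmapsto\frac{\p\bar\p\ip{x,x}}{\bar\p-\p}\bmod\mi_F.
\]
This form takes the value $\sum a_ib_i$ at $\sum_{i\leq t}(\p^{-1}a_ie_i+b_ie'_i)$, so it is split. In each case, $\Lambda\mapsto\Lambda/M$ identifies $\BB_M$ with the set of maximal totally isotropic subspaces, where in the last case the quadratic form is required to vanish. For $t=1$ there are $\nu+1$ of them, where
\[
\nu=1\quad\text{if $E/F$ is ramified},\qquad\nu=q\quad\text{otherwise}.
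\]

Now fix $\Lambda_0\in\BB$. For an isotropic line $u$ in $\wt\Lambda_0$, let $\Lambda_0(u)$ be the inverse image of $u^\perp$ in $\Lambda_0$. By Lemma~\ref{lem:basis}, this is a lattice of the above shape with $t=1$. We call the $\nu$ elements of $\BB_{\Lambda_0(u)}$ other than $\Lambda_0$ the \emph{neighbours of $\Lambda_0$ in the direction $u$}. For a subspace $A$ of $\wt\Lambda_0$, let $T_A$ be the sum of $f_\Lambda$ over all neighbours $\Lambda$ of $\Lambda_0$ whose direction lies in $A$.

\begin{lem}\label{lem:hua}
For every subspace $A$ of $\wt\Lambda_0$, we have
\[
T_A-q_E^{\dim A-n}\,T_{A^\perp}\in Rf_{\Lambda_0}.
\]
\end{lem}
\begin{proof}
Let $Y$ be a Lagrangian of $V^\square$, and let $\wt Y$ be the reduction of $Y\cap\Lambda_0$. For $M=\Lambda_0(u)$, we have $M_Y=\Lambda_0$ if and only if $\wt Y\not\subset u^\perp$, that is, $u\not\subset\wt Y$. By (\ref{eq:dist}),
\[
\frac{T_u(Y,D)}{f_{\Lambda_0}(Y,D)}=\begin{cases}\nu X,&u\not\subset\wt Y,\\ X^{-1}+\nu-1,&u\subset\wt Y.\end{cases}
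\]
Let $i_A$ be the number of isotropic lines in $A$. Summing over these lines, we get
\[
\frac{T_A(Y,D)}{f_{\Lambda_0}(Y,D)}=i_A\nu X+(X^{-1}+\nu-1-\nu X)\frac{|A\cap\wt Y|-1}{q_E-1}.
\]
Since $A^\perp\cap\wt Y=(A+\wt Y)^\perp$, we have $|A\cap\wt Y|=q_E^{\dim A-n}|A^\perp\cap\wt Y|$. So the terms which depend on $Y$ cancel.
\end{proof}

\subsection{The invariants of $K(\LL)$}\label{ss:key}
Let $\LL$ be an even lattice in $V$. We let $K(\LL)$ act on $V^\square$ through the first factor, and write $e_\LL$ for the average over $K(\LL)$. The next lemma is a form of Witt's theorem, proved by the classical method of reflections.

\begin{lem}\label{lem:witt}
Let $\Lambda_0\in\BB$, put $U=\LL\cap\Lambda_0$, and let $\wt U$ be the image of $U$ in $\wt\Lambda_0$. Let $u,u'$ be isotropic lines in $\wt\Lambda_0$, neither orthogonal to $\wt U$. Suppose that they have generators whose difference lies in $\wt U$. Then any neighbour $\Lambda$ of $\Lambda_0$ in the direction $u$ is $K(\LL)$-conjugate to any neighbour $\Lambda'$ in the direction $u'$.
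\end{lem}
\begin{proof}
We can write
\[
\Lambda=\Lambda_0(u)+\ri\p^{-1}v,\qquad\Lambda'=\Lambda_0(u')+\ri\p^{-1}v',
\]
where $v,v'\in\Lambda_0$ lift the given generators. We may change $v$ by an element of $\p\Lambda_0(u)$, and $v'$ by an element of $\p\Lambda_0(u')$. Since $\Lambda_0=\Lambda_0(u')+U$, we have $v'-v\in U+\p\Lambda_0(u')$. So we may assume $v'-v\in U$.

The lattices $\Lambda$ and $\Lambda'$ are even, so $\ip{v,v}$ and $\ip{v',v'}$ lie in $\dd_2$. Also $\ip{v,U}=\ip{v',U}=\ri$. By Lemma~\ref{lem:hensel}, we can make $v$ and $v'$ isotropic by adding elements of $\mi^2U$. This changes neither $\Lambda$ nor $\Lambda'$. It now suffices to find an element of $K(\LL)$ which stabilizes $\Lambda_0$ and maps $v$ to $v'$.

Suppose first that $a=\ip{v,v'}$ is a unit. Put $y=v'-v\in U$, so that $\ip{v,y}=a$ and $\ip{y,y}=\bar a-a$. Then
\[
\tau(w)=w+a^{-1}\ip{w,y}y
\]
is an isometry with $\tau(v)=v'$. It is trivial on $V^-$. It lies in $K(\LL)$ and stabilizes $\Lambda_0$, because $y\in\LL\cap\Lambda_0$.

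Suppose next that $\ip{v,v'}\in\mi$. A vector space is not the union of two proper subspaces. Hence there is $x\in U$ with $\ip{v,x}=1$ and $\ip{v',x}\in\ri^\times$. Choose $\beta\in\ri$ with $\beta-\bar\beta=-\ip{x,x}$. Replacing $\beta$ by $\beta+1$ if necessary, we may assume that $\beta$ is a unit. Then $v''=v+\beta^{-1}x$ is isotropic, lies in $v+U$, and pairs to a unit with both $v$ and $v'$. We apply the first case to $(v,v'')$ and to $(v'',v')$.
\end{proof}

\begin{thm}\label{thm:key}
For every even lattice $\LL$ in $V$, we have
\[
e_\LL\Sph=\sum_{\Lambda\in\BB,\ \Lambda\supset\LL}Rf_\Lambda.
\]
\end{thm}
\begin{proof}
Denote the right hand side by $\Sph_\LL$. It is fixed by $K(\LL)$, by Lemma~\ref{lem:glue}. We show that $e_\LL f_\Lambda\in\Sph_\LL$ for all $\Lambda\in\BB$, by induction on
\[
\rho(\Lambda)=[\LL:\LL\cap\Lambda].
\]
The case $\rho(\Lambda)=0$ is clear.

Let $\rho(\Lambda)>0$. Choose $x\in\LL$ with $x\notin\Lambda$ and $\p x\in\Lambda$. Put
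\[
M=\{y\in\Lambda\mid\ip{y,x}\in\ri\},\qquad\Lambda_0=M+\ri x.
\]
Then $[\Lambda:M]=[\Lambda_0:M]=1$, and $\Lambda_0$ is even because $\LL$ is. So $\Lambda_0\in\BB$. The lattice $U=\LL\cap\Lambda_0$ contains $\LL\cap\Lambda$ and $x$, whence $\rho(\Lambda_0)<\rho(\Lambda)$.

Choose $w\in\Lambda$ with $\ip{w,x}=\p^{-1}$. The image of $\p w$ spans an isotropic line $u$ in $\wt\Lambda_0$, and $M=\Lambda_0(u)$. Thus $\Lambda$ is a neighbour of $\Lambda_0$ in the direction $u$, and $u$ is not orthogonal to $\wt U$.

A neighbour $\Lambda'$ of $\Lambda_0$ whose direction is orthogonal to $\wt U$ contains $U$. So $\rho(\Lambda')\leq\rho(\Lambda_0)$, and $e_\LL f_{\Lambda'}\in\Sph_\LL$ by induction. Likewise $e_\LL f_{\Lambda_0}\in\Sph_\LL$. Lemma~\ref{lem:hua} therefore gives
\begin{equation}\label{eq:TA}
e_\LL T_A\in\Sph_\LL\quad\text{for every subspace }A\supset\wt U.
\end{equation}

Put $T=T_{\wt U}$ if $u\subset\wt U$, and $T=T_{\wt U+u}-T_{\wt U}$ otherwise. Then $e_\LL T\in\Sph_\LL$ by (\ref{eq:TA}). The element $T$ is the sum of $f_{\Lambda'}$ over a set of neighbours which contains $\Lambda$. The direction of each of them has a generator congruent to a generator of $u$ modulo $\wt U$. If this direction is orthogonal to $\wt U$, then $e_\LL f_{\Lambda'}\in\Sph_\LL$. If not, then $e_\LL f_{\Lambda'}=e_\LL f_\Lambda$ by Lemma~\ref{lem:witt}. Hence a positive integer multiple of $e_\LL f_\Lambda$ lies in $\Sph_\LL$.
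\end{proof}

\subsection{The zeta integral is a scalar}\label{ss:scalar}
By Theorem~\ref{thm:Y} (i), (\ref{eq:equiv}) and (\ref{eq:ZfL}), the space $Z(\Sph)$ is a non-zero $R$-submodule of $\EE\otimes L(s+\frac12,\pi)R$, stable under $G\times G$. The representation $\EE$ of $G\times G$ is irreducible, with only scalar endomorphisms, and $R$ is a principal ideal domain. Hence there is a unique rational function $z(X)$ with $z(0)=1$ such that
\begin{equation}\label{eq:z}
Z(\Sph)=\EE\otimes z(X)R.
\end{equation}
We put
\[
Q(X)=\frac{b(X)z(X)}{L(s+\frac12,\pi)},\qquad\kappa=\kappa_1-[D_0^\sharp:D_0].
\]
The rational function $Q$ is regular on $\Omega$, and $Q(0)=1$. The integer $\kappa$ does not depend on $\pi$.

\begin{prop}\label{prop:scalar}
Let $\LL$ be an even lattice with $\pi^{K(\LL)}\neq0$.

(i) We have $Z_\LL=zB_\LL$, with $B_\LL\in\End(\pi^{K(\LL)})[X]$ and $B_\LL(0)=1$. There is a constant $C\neq0$ such that
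\begin{equation}\label{eq:feL}
Q(X^*)B_\LL(X^*)=C\,X^{c(\pi)+\kappa-[\LL^\sharp:\LL]}\,Q(X)B_\LL(X).
\end{equation}

(ii) If $\LL$ is a newform lattice, then $B_\LL=1$.
\end{prop}
\begin{proof}
(i) By (\ref{eq:ZfL}) and (\ref{eq:z}), $B_\LL=Z_\LL/z$ is a Laurent polynomial. It is a polynomial with constant term $1$, since $Z_\LL(0)=1$ and $z(0)=1$. From $[\LL^\sharp:D_0]=[D_0^\sharp:\LL]$, we get
\[
2[\LL^\sharp:D_0]=[\LL^\sharp:\LL]+[D_0^\sharp:D_0].
\]
So (\ref{eq:feL}) is (\ref{eq:fe}) for $\Lambda=\Lambda_\LL$.

(ii) Let $\pi(e_\LL)\in\EE$ be the projector onto $\pi^{K(\LL)}$. By (\ref{eq:z}), there is $f\in\Sph$ with $Z(f)=z\,\pi(e_\LL)$. By (\ref{eq:equiv}), we may replace $f$ by $e_\LL f$. Theorem~\ref{thm:key} then writes $f$ as an $R$-linear combination of sections $f_\Lambda$ with $\Lambda\supset\LL$.

Consider one such $\Lambda$, and put $\LL'=\Lambda\cap V$. If $\LL'\neq\LL$, then $\pi^{K(\LL')}=0$ by maximality. Since $K(\LL')$ fixes $f_\Lambda$, we get $Z(f_\Lambda)=0$. If $\LL'=\LL$, then Lemma~\ref{lem:glue} shows that $Z(f_\Lambda)$ is a monomial multiple of $\pi(g)Z_\LL$ for some $g\in G$. Multiplying on the left by $\pi(e_\LL)$, we obtain
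\[
1=B'(X)B_\LL(X)\quad\text{for some }B'\in\End(\pi^{K(\LL)})\otimes R.
\]
So $\det B_\LL$ is a unit of $R$. As $B_\LL(0)=1$, this means $\det B_\LL=1$.

On the other hand, (\ref{eq:feL}) says that $B_\LL(X^*)$ is the product of $B_\LL(X)$ and a scalar rational function. Comparing the terms of lowest order at $X=0$, we see that the leading coefficient of $B_\LL$ is a non-zero scalar. Hence
\[
0=\deg\det B_\LL=\dim\pi^{K(\LL)}\cdot\deg B_\LL,
\]
and $B_\LL=1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:pf}
It remains to compute $Q$ and $\kappa$. We do this in subsections~\ref{ss:Q} and \ref{ss:kappa} respectively.

\subsection{The zeros of $Q$}\label{ss:Q}
The following lemma will show that these zeros are simple.

\begin{lem}\label{lem:sqfree}
The square-free polynomial $\Delta(X)=\prod_{i=0}^{n-1}(1-q_E^iX)(1+\nu q_E^iX)$ satisfies $\Delta\II\subset\Sph$.
\end{lem}
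\begin{proof}
Take $\Lambda_1\in\BB$ with a basis as in Lemma~\ref{lem:basis}, and let $M$ be spanned by all the $e_i$ and $\p e'_i$. For $\Lambda\in\BB_M$, let $\varphi_\Lambda\in\II$ be the product of $f_\Lambda$ and the characteristic function of $\{Y\mid M_Y=\Lambda\}$. By (\ref{eq:dist}),
\[
f_\Lambda=\sum_{\Lambda'\in\BB_M}X^{\partial(\Lambda,\Lambda')}\varphi_{\Lambda'}.
\]
By subsection~\ref{ss:nb}, the set $\BB_M$ with the distance $\partial$ is a dual polar graph of type $C_n$, ${}^2\!A_{2n-1}$ or $D_n$. Its distance matrices are simultaneously diagonalizable. On the $j$-th common eigenspace, $0\leq j\leq n$, the $k$-th distance matrix has eigenvalue
\[
\sum_{a+a'=k}(-1)^a\nu^{a'}q_E^{\binom a2+\binom{a'}2}\binom ja_{q_E}\binom{n-j}{a'}_{q_E}
\]
(\cite{Stanton}; see \cite{BCIM} section 6). By the $q$-binomial theorem, the matrix $(X^{\partial(\Lambda,\Lambda')})$ acts on this eigenspace by
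\[
\prod_{i=0}^{j-1}(1-q_E^iX)\prod_{i=0}^{n-j-1}(1+\nu q_E^iX).
\]
All these polynomials divide $\Delta$, and the eigenspaces do not depend on $X$. Hence $\Delta\varphi_{\Lambda_1}\in\Sph$.

We claim that the $H$-translates of $\varphi_{\Lambda_1}$ span $\II$ over $R$. The Lagrangians transversal to $\sum Ee_i$ form an open chart. Each has a unique basis of the form $e'_i+\sum_j\beta_{ij}e_j$, with $\beta$ hermitian. Evaluating a section at the lattice spanned by this basis gives a function of $\beta$. The section $\varphi_{\Lambda_1}$ is supported in the chart, and it is the characteristic function of the integral matrices. Its translates under the stabilizer of $\sum Ee_i$ include, up to units of $R$, the characteristic functions of arbitrarily small balls around any point. So they span all sections with compact support in the chart. Finitely many translates of the chart cover the compact space of Lagrangians, and the claim follows.
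\end{proof}

\begin{prop}\label{prop:Q}
We have $Q=Q_\pi$.
\end{prop}
\begin{proof}
Apply (\ref{eq:feL}) to a newform lattice. It shows that $Q(X^*)$ is a monomial multiple of $Q(X)$. Since $Q$ is regular on $\Omega$ and at $0$, it is a polynomial. Its zeros, with multiplicities, are stable under $\alpha\mapsto\alpha^*$. The same holds for $Q_\pi$, and both have constant term $1$. So it suffices to compare their zeros in $\Omega$. Those of $Q_\pi$ are simple, and they are the points $\alpha_W\in\Omega$ with $W\in\WW^\pm$ and $\theta_W(\pi)=0$.

Let $\alpha\in\Omega$. By Theorem~\ref{thm:Y}, evaluation of $Z(f)/L(s+\frac12,\pi)$ at $\alpha$ gives a non-zero $G\times G$-map
\[
Z_\alpha:I_\alpha\longrightarrow\EE.
\]
Choose $f\in\II$ with $Z_\alpha(f)\neq0$. Then $\Delta f\in\Sph$ by Lemma~\ref{lem:sqfree}, so (\ref{eq:z}) shows that $Q$ vanishes at $\alpha$ to order at most one. Also by (\ref{eq:z}), $Q(\alpha)=0$ if and only if $Z_\alpha(S_\alpha)=0$. By Proposition~\ref{prop:KS} (i), this can happen only if $\alpha=\alpha_W$ for some $W\in\WW^\pm$.

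So let $\alpha=\alpha_W$, and recall that $S_\alpha=\mathcal R(W)$. The group $1\times G$ acts on $\EE$ by a multiple of $\pi$. It acts on $\omega_{V^\square,W}$ by a multiple of $\omega_{V^-,W}$, which is isomorphic to $\omega_{V,W}$ because $W$ is isometric to its negative. Therefore $Z_\alpha(S_\alpha)\neq0$ implies $\theta_W(\pi)\neq0$.

If instead $Z_\alpha(S_\alpha)=0$, then $Z_\alpha$ factors through $I_\alpha/S_\alpha\simeq\mathcal R(W')$. The same argument gives $\theta_{W'}(\pi)\neq0$, so $m_c^\pm(\pi)\leq2N-\dim W$. By (\ref{eq:cons}), we get $m^\pm(\pi)\geq\dim W+2$, that is, $\theta_W(\pi)=0$. Hence $Q(\alpha_W)=0$ if and only if $\theta_W(\pi)=0$.
\end{proof}

Comparing the orders at $X=0$ in (\ref{eq:feL}), we now obtain
\begin{equation}\label{eq:deg}
[\LL^\sharp:\LL]=c(\pi)+\delta(\pi)+\kappa+\deg B_\LL
\end{equation}
for every $\pi$ and every even lattice $\LL$ with $\pi^{K(\LL)}\neq0$.

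\subsection{The constant $\kappa$}\label{ss:kappa}
Since $\kappa$ is independent of $\pi$, one representation of $G$ determines it.

\begin{lem}\label{lem:kappa}
We have $\kappa=0$ if $n$ is even, and $\kappa=d$ if $n$ is odd.
\end{lem}
\begin{proof}
Suppose first that $V$ is anisotropic, so that $E\neq F$ and $n=1$ or $2$. Take $\pi=\mathbf 1$, which is tempered. Let $\zeta_E(s)=(1-q_E^{-s})^{-1}$. By (\ref{eq:triv}),
\[
L(s,\mathbf 1)=\zeta_E(s+\tfrac{n-1}2),\qquad c(\mathbf 1)=n-1.
\]
As $V$ is anisotropic, $\LL=\{x\mid\ip{x,x}\in\dd\}$ is a lattice. It is the unique maximal even lattice, hence $G$-stable and a newform lattice for $\mathbf 1$. Put $\lambda=[\LL^\sharp:\LL]$. Then $z=Z_\LL$ is a polynomial, of degree $\max_gj_\LL(g)$. By Proposition~\ref{prop:Q},
\begin{equation}\label{eq:cal}
\max_{g\in G}j_\LL(g)=\delta(\mathbf 1)-1+\deg b^{-1}.
\end{equation}

Assume that $n=2$ or that $E/F$ is unramified. Then $G$ contains an element $g$ whose eigenvalues are primitive $(q+1)$-th roots of unity. For $n=2$, this holds because $\mathrm{SU}(V)$ is the norm one group of the quaternion division algebra over $F$. Since $\det(g-1)$ is a unit, $j_\LL(g)=\lambda$, which is the largest possible value. Here $\deg b^{-1}=n$. So (\ref{eq:cal}) reads $\lambda=\delta(\mathbf 1)+c(\mathbf 1)$, and $\kappa=0$.

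Assume that $n=1$ and $E/F$ is ramified. Then $\LL^\sharp/\LL$ is cyclic of length $\lambda\geq d$. The elements of $G$ are the quotients $g=t/\bar t$, and the least valuation of $g-1$ is $d-1$, attained at $t=\p$. Here $\deg b^{-1}=2$. So (\ref{eq:cal}) reads $\lambda-d+1=\delta(\mathbf 1)+1$, and $\kappa=d$.

In general, let $V$ have Witt index $r$ and anisotropic kernel $V_0$. We allow $V_0=0$. In that case the trivial representation occurs for every $W$, the relation (\ref{eq:cons}) holds, and $c(\mathbf 1)=\delta(\mathbf 1)=0$. Put $\pi_0=\mathbf 1$, and let $\pi_i=\mu_i\rtimes\pi_{i-1}$, $1\leq i\leq r$, be induced from the stabilizer of an isotropic line. We take the $\mu_i$ to be unramified unitary characters of $E^\times$ in general position. Then each $\pi_i$ is irreducible and tempered, and $c(\pi_i)=c(\pi_0)$ by multiplicativity.

We claim that $\delta(\pi_i)=\delta(\pi_{i-1})$. Let $W$ be the first occurrence of $\pi_{i-1}$ in one of the four towers, and let $W_1$ be the next space in that tower. Consider the Jacquet module, along the stabilizer of an isotropic line, of the Weil representation attached to $W_1$. By Kudla's filtration (\cite{Kudla} Theorem 2.8, \cite{MVW} Chapter 3), it has a submodule which maps onto $\mu\otimes\pi_{i-1}$ for every character $\mu$, and $E^\times$ acts on the quotient by a single character. For $\mu_i$ in general position, the whole Jacquet module therefore maps onto $\mu_i\otimes\pi_{i-1}$. Frobenius reciprocity gives $\theta_{W_1}(\pi_i)\neq0$.

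Thus each of the four first occurrence indices grows by at most $2$. Since $N$ grows by $2$, the relation (\ref{eq:cons}) shows that each grows by exactly $2$. This proves the claim.

The representation $\pi_r$ is induced from a character which is trivial on all compact subgroups of the minimal parabolic subgroup. So it has a non-zero fixed vector under every open compact subgroup, and any maximal even lattice $\LL$ is a newform lattice for it. If $e\in\LL$ is primitive and isotropic, then $\ip{e,\LL}=\ri$, since otherwise $\LL+\ri\p^{-1}e$ would be even. It follows that $\LL$ is the orthogonal sum of $r$ self-dual hyperbolic planes and a maximal even lattice in $V_0$. So the quantities $[\LL^\sharp:\LL]$, $c$ and $\delta$ are the same for $(V,\pi_r)$ as for $(V_0,\mathbf 1)$. Since $n\equiv\dim V_0\pmod 2$, the lemma follows from (\ref{eq:deg}).
\end{proof}

By Lemma~\ref{lem:kappa}, equation (\ref{eq:deg}) becomes
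\[
\ell(\LL)=c(\pi)+\delta(\pi)+\deg B_\LL.
\]
For a newform lattice we have $B_\LL=1$, by Proposition~\ref{prop:scalar} (ii). A lattice of least level with $\pi^{K(\LL)}\neq0$ is a newform lattice, so this proves Theorem~\ref{thm:main} (i). Parts (ii) and (iii) follow from $Z_\LL=zB_\LL$, Proposition~\ref{prop:Q} and (\ref{eq:feL}). The proof of Theorem~\ref{thm:main} is complete.

\end{document}
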